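\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}
\def\de{\delta}
\def\ve{\varepsilon}
\def\Area{\operatorname{Area}}
\def\Vol{\operatorname{Vol}}
\def\div{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\numberwithin{equation}{section}

\begin{document}
\title{Isoperimetric domains in non-unimodular metric Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem for large volumes in every non-unimodular
three-dimensional metric Lie group with positive Milnor $D$-invariant, and in particular
in every negatively curved homogeneous 3-manifold. For each large volume the solution is
unique up to left translation, and it is a ball bounded by a constant mean curvature sphere.
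For metrics close to the hyperbolic one we obtain the same conclusion for all volumes,
which proves the Isoperimetric Domains Conjecture for an open set of non-unimodular
metric Lie groups.

\smallskip\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q20, 53C42.

\smallskip\noindent{\it Key words and phrases:} Isoperimetric problem, constant mean curvature,
index one, metric Lie group, homogeneous 3-manifold.
\end{abstract}
\maketitle

\section{Introduction.}

This paper concerns the domains of least boundary area for a given volume in a homogeneous
manifold $X$ diffeomorphic to $\R^3$. The ambient spaces that we consider are the semidirect
products $X=\R^2\rtimes_A\R$, with the left invariant metric
\[
|e^{-zA}dp|^2+dz^2,\qquad (p,z)\in\R^2\times\R,
\]
for which ${\rm trace}(A)=2$ and the Milnor invariant $D=\det A$ is positive. After an
orthogonal change of coordinates,
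\begin{equation}\label{eq:A}
A=A(\alpha,\beta)=\begin{pmatrix}1+\alpha&-(1-\alpha)\beta\\(1+\alpha)\beta&1-\alpha\end{pmatrix},
\qquad \alpha\in[0,1),\ \beta\geq0 .
\end{equation}
Up to scaling, this family contains all homogeneous 3-manifolds of negative sectional
curvature~\cite{He}. For $\alpha=0$ it gives the hyperbolic space $\H^3$. For $\alpha>0$ the
isometry group has dimension three, and if also $\beta>0$ it contains no reflections;
see~\cite{MP}.

The radius estimates for stable minimal surfaces of Meeks, Mira and P\'erez~\cite{MMP} were
one step towards the classification of constant mean curvature spheres by Meeks, Mira, P\'erez
and Ros~\cite{MMPR2}. In the spaces above, that classification gives exactly one immersed
sphere $S_H$ for each mean curvature $H>1$. These spheres are expected to solve the
isoperimetric problem. The \emph{Isoperimetric Domains Conjecture}
(\cite[Conjecture~15.18]{MPT}; see also \cite{MMPR1,MP}) makes three assertions about any
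metric Lie group diffeomorphic to $\R^3$: isoperimetric domains are balls; they are determined
by their volume up to left translation; and every $S_H$ is embedded and bounds one of them.

The conjecture is classical in $\R^3$ and $\H^3$. It was proved in $\H^2\times\R$ by Hsiang and
Hsiang~\cite{HH}, and recently in ${\rm Nil}_3$ by Espinar and Mira~\cite{EM}. All these spaces
are rotationally symmetric, and their spheres are explicit. When the isometry group has
dimension three, Alexandrov reflection gives the first assertion if $A$ is diagonal, as in the
standard ${\rm Sol}_3$ (see~\cite{DM}), but it does not give uniqueness. For a general $X$, it is
shown in~\cite{MMPR1} that the mean curvatures of large isoperimetric surfaces tend to half the
Cheeger constant; their topology and uniqueness are left there as a conjecture. (The first
assertion was announced in general in the preprint~\cite{CMY}. The later works \cite{EM,MPT}
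treat it as open, and we do not use it.)

Our main result proves all three assertions for large volumes, with no assumption of symmetry
or of closeness to a model space. We write $I(V)$ for the isoperimetric profile of $X$.

\begin{theorem}\label{th:large}
Let $X=\R^2\rtimes_A\R$ with ${\rm trace}(A)=2$ and $\det A>0$. There exist $V_0,c,C>0$ and
$H_0>1$, locally uniform in $A$, such that:
\begin{enumerate}[1.]
\item For each $V\geq V_0$, the isoperimetric domain of volume $V$ is unique up to left
translation, and it is a ball bounded by one of the spheres $S_H$.
\item For each $H\in(1,H_0]$, the sphere $S_H$ is embedded and bounds an isoperimetric domain.
\item For $V\geq V_0$ and $H$ as in item~1, $c\leq (H-1)V\leq C$ and
$c\log V\leq I(V)-2V\leq C\log V$.
\end{enumerate}
\end{theorem}

Since $V_0$ is locally uniform, the remaining volumes can be treated by perturbation near $\H^3$.

\begin{theorem}\label{th:all}
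For every $\beta_0>0$ there is $\alpha_0>0$ such that the Isoperimetric Domains Conjecture holds,
for all volumes and all $H>1$, in $\R^2\rtimes_{A(\alpha,\beta)}\R$ whenever
$\alpha\leq\alpha_0$ and $\beta\leq\beta_0$.
\end{theorem}

We do not settle the conjecture for intermediate volumes when $A$ is arbitrary, and the method
does not apply when $D\leq0$ or when $X$ is unimodular.

The proof rests on the fact that horizontal faces looking downwards cost nothing for the
functional $\Area-2\Vol$. In Section~\ref{sec:excess} we use this to cut domains along horizontal
planes and reassemble the pieces at logarithmic cost. There we also show that the lower part of a
large isoperimetric surface is a graph, by means of a barrier constructed in the Appendix. In
Section~\ref{sec:top} we prove that this graph has no holes, and we find on it a closed curve
along which a Killing field points outwards. The rest of the surface is then a Killing graph, and
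so the genus is zero. In Section~\ref{sec:uniq} we compute asymptotically the derivative of the
volume enclosed by $S_H$, and deduce both theorems.

\section{Background material on non-unimodular metric Lie groups.}

\subsection{Semidirect products.}
We refer to \cite{MMP,MP} for details. The left translations of $X$ are generated by the maps
$(p,z)\mapsto(p+p_0,z)$ and $(p,z)\mapsto(e^{sA}p,z+s)$. The columns of $e^{zA}$ define horizontal
fields $E_1,E_2$, which form with $E_3=\partial_z$ a left invariant orthonormal frame. The volume
element is $e^{-2z}dp\,dz$, and
\[
\div E_1=\div E_2=0,\qquad \div E_3=-2 .
\]
The plane $\{z=t\}$ is flat, with norm $|p|_t=|e^{-tA}p|$, and it has mean curvature one with
respect to $E_3$. We put
\[
\xi=e^{-zA}p .
\]
The Killing field $F=(Ap)\cdot\partial_p+\partial_z$ has components $(A\xi,1)$ in the frame, and
its orbits are the fibers of $\xi\colon X\to\R^2$.

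{\it From now on $A$ ranges over a fixed compact set $\cA$ of matrices with trace two and
positive determinant.} The letters $c,C$ denote positive constants that may change from line to
line. They depend only on $\cA$ and on the parameters fixed in the statement being proved. For
example, $|p|_t\leq e^{C|t-s|}|p|_s$.

\subsection{Surfaces of constant mean curvature.}
Let $\Sigma=\partial\Omega$ be a closed embedded surface. We write its \emph{outward} unit normal
in the frame as $N=(n,\nu)\in\R^2\times\R$. Viewed as a map to the unit sphere, this is the left
invariant Gauss map $G$. Note that
\begin{equation}\label{eq:n}
|\nabla z|=|n|,\qquad |n|^2\leq2(1+\nu).
\end{equation}
We call $\Sigma$ an \emph{$H$-surface} if it has constant mean curvature $H$ with respect to $-N$,
and we always write
\[
H=1+\de .
\]
The Jacobi operator is $L=\Delta+q$, where $q=|\sigma|^2+{\rm Ric}(N)$ and $\sigma$ is the second
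fundamental form. The normal component of $F$ is the Jacobi function
\[
v=\nu+\langle A\xi,n\rangle .
\]
If $\Sigma$ is connected and has index one, then by Courant's theorem every nonzero Jacobi
function has exactly two nodal domains.

The shape operator is the sum of $dG$ and a term depending only on $G$. Hence
$q=q_0(G)+O(|dG|+|dG|^2)$ for a smooth function $q_0$ on the unit sphere. This function is even in
$n$, because $(p,z)\mapsto(-p,z)$ is an isometric automorphism. It vanishes at $\nu=-1$, because
$v$ is a nonzero constant on a horizontal plane. Therefore
\begin{equation}\label{eq:q}
|q|\leq C\,(1+\nu+|dG|+|dG|^2).
\end{equation}

We will need the flux formula of \cite{KKS} for $F$. Let $\gamma$ be a Jordan curve in a regular
level $\Sigma\cap\{z=t\}$ that bounds a subdomain of $\Sigma\cap\{z\leq t\}$, and suppose that $n$
points out of the horizontal disk bounded by $\gamma$. Let $a$ be the area of this disk. The
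upward conormal along $\gamma$ is $(-\nu n/|n|,|n|)$, so the divergence theorem gives
\[
\int_\gamma\Big(|n|-\nu\frac{\langle A\xi,n\rangle}{|n|}\Big)=2Ha
=H\int_\gamma\frac{\langle A\xi,n\rangle}{|n|}.
\]
Substituting $\langle A\xi,n\rangle=v-\nu$, we get
\begin{equation}\label{eq:flux}
\int_\gamma\frac{(H+\nu)(v-1)}{|n|}=-\de\int_\gamma\frac{1-\nu}{|n|}.
\end{equation}

Where $\nu<0$, the surface is locally a graph $z=u(p)$ with $\Omega$ above it. Put
$B(u)=e^{-2u}e^{uA}e^{uA^T}$ and $W=(1+|e^{uA^T}Du|^2)^{1/2}=-1/\nu$. Then $u$ is critical for
$\int e^{-2u}(W-H)\,dp$, that is,
\begin{equation}\label{eq:graph}
\div\Big(\frac{B(u)Du}{W}\Big)=2e^{-2u}(H-W)+\frac{\langle(2B+B')(u)Du,Du\rangle}{2W}.
\end{equation}

\begin{lemma}\label{lem:est}
Let $M\geq1$, and let $u$ solve \eqref{eq:graph} on a $|\cdot|_t$-disk of radius $r\geq1$, with
$|u-t|\leq M$, $\nu\leq-1/2$ and $0\leq\de r^2\leq M$. Then on the concentric disk of radius $r/2$
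we have $|D^ku|\leq C_kr^{-k}$ for all $k\geq1$, the derivatives being measured with $|\cdot|_t$.
In particular, $|n|\leq C/r$ and $|q|\leq C/r^2$ there.
\end{lemma}
\begin{proof}
After a left translation, $t=0$. The function $\tilde u(p)=u(rp)$ is a bounded solution on the
unit disk of a uniformly elliptic equation in divergence form, with right-hand side bounded by
$C(\de r^2+|D\tilde u|^2)$. The natural structure conditions hold with constants independent of
$r$. The interior estimates of \cite[Chapter~4]{LU}, Schauder theory and \eqref{eq:q} give the
lemma.
\end{proof}

\subsection{Isoperimetric domains and $H$-spheres.}
The following facts can be found in \cite[Theorem~1.4 and Section~2.1]{MMPR1}.
\begin{enumerate}[({I}1)]
\item For every $V>0$ there is a smooth compact isoperimetric domain of volume $V$. The boundary
of any such domain is a connected $H$-surface which is stable for volume-preserving variations.
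It has index one, since Killing fields produce Jacobi functions that change sign.
\item Each one-sided derivative of $I$ at $V$ equals $2H$ for some isoperimetric domain of
volume $V$.
\item For $V\geq1$, isoperimetric surfaces satisfy $|\sigma|\leq C$.
\end{enumerate}
The bound in (I3) is uniform in $A$. Indeed, $H$ is bounded by Lemma~\ref{lem:dil} below, so
otherwise a blow-up would produce a complete, non-flat, two-sided minimal surface in $\R^3$ that
is stable for volume-preserving variations, contrary to~\cite{dS}.

From \cite[Theorem~1.1 and Proposition~3.4]{MMPR2} we use:
\begin{enumerate}[(S)]
\item For each $H>1$ there is an immersed $H$-sphere $S_H$ in $X$, unique up to left translation.
It has index one, its left invariant Gauss map is an orientation-preserving diffeomorphism, and
it depends smoothly on $H$.
\end{enumerate}
In particular, $z$ has exactly two critical points on $S_H$. The next lemma is a quantitative
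consequence of (S); the computation is the one behind the $H$-potential of \cite{DM,MP}.

\begin{lemma}\label{lem:ell}
Let $1<H\leq2$ and $\ell=(H+\nu)^{-1/2}$. On $S_H$,
\[
|\sigma|\leq C,\qquad |dG|+|q|\leq C\ell^{-2},\qquad |\nabla z|\leq2\ell^{-1},\qquad|\nabla\ell|\leq C .
\]
\end{lemma}
\begin{proof}
Regard $dG$ as an endomorphism $(m_{ij})$ of the tangent plane, in an orthonormal basis
$Y_1,Y_2$. It is the difference between $\nabla N$ and the covariant derivative of the left
invariant extension of $N$, whose divergence is $-2\nu$. Thus $m_{11}+m_{22}=2(H+\nu)$ and
$|m_{12}-m_{21}|=|\langle N,[Y_1,Y_2]\rangle|$, with the bracket taken in the Lie algebra. This
bracket is horizontal and has length at most $C|n|$, so $|m_{12}-m_{21}|\leq C|n|^2$. By (S),
$\det dG>0$, and so
\[
|dG|^2=(m_{11}+m_{22})^2+(m_{12}-m_{21})^2-2\det dG\leq C\ell^{-4}.
\]
The other bounds follow from \eqref{eq:n}, \eqref{eq:q} and $|\nabla\nu|\leq|n|\,|dG|$.
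\end{proof}

We fix a constant $C_0$ that bounds $|\sigma|$ both in (I3) and in Lemma~\ref{lem:ell}.

\section{The excess of a domain and the lower part of its boundary.}\label{sec:excess}

Since $\div E_3=-2$, every bounded set $\Omega$ of finite perimeter satisfies
\[
\cE(\Omega):=\Area(\partial\Omega)-2\Vol(\Omega)=\int_{\partial\Omega}(1+\nu).
\]
We call the integral of $1+\nu$ over a part of $\partial\Omega$ the \emph{excess} of that part,
and write for instance $\cE(s<z<t)$. Let $J(V)=I(V)-2V$ be the least excess for volume $V$.

\begin{lemma}\label{lem:dil}
If $\partial\Omega$ is an $H$-surface and $V=\Vol(\Omega)$, then $0<2\de V\leq\cE(\Omega)$. The
function $J$ is increasing and strictly concave. If $\Omega$ is isoperimetric, then
\begin{equation}\label{eq:dV}
\de V\leq J(V)-J(V/2).
\end{equation}
\end{lemma}
\begin{proof}
As in \cite{EM}, we deform by dilating automorphisms. The image of $\Omega$ under
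$(p,z)\mapsto(\sqrt s\,p,z)$ has volume $sV$ and excess
\[
f(s)=\int_{\partial\Omega}\big(\sqrt{s|n|^2+s^2\nu^2}+s\nu\big).
\]
This function is strictly concave and $f(0)=0$. By the first variation formula,
$2\de V=f'(1)=\frac12\int(1+\nu)^2$, which lies in $(0,f(1)]$. If $\Omega$ is isoperimetric, then
$J(sV)\leq f(s)<J(V)+2\de V(s-1)$ for all $s\neq1$. This gives the remaining statements.
\end{proof}

The hypothesis $D>0$ enters through the next lemma. The horn in its proof is a tapered analogue
of the $F$-invariant cylinders over ellipses used in \cite{MMP}.

\begin{lemma}[Cutting and pasting]\label{lem:cut}
Let $\Omega^-\subset\{z\leq t_1\}$ and $\Omega^+\subset\{z\geq t_2\}$ be bounded sets of finite
perimeter. Suppose that the face of $\Omega^-$ in $\{z=t_1\}$ lies in a disk of radius $R$, and
that the face of $\Omega^+$ in $\{z=t_2\}$ contains a disk of radius $r$. Let $\cE^\pm$ be the
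excess of $\partial\Omega^\pm$ with these faces removed. Then
\[
J\big(\max\{\Vol(\Omega^-),R^2\}\big)\leq\cE^-+\cE^++C\log(2+R/r).
\]
We allow $\Omega^-=\emptyset$, and also $\Omega^+=\emptyset$ with $r=1$. In particular,
$J(V)\leq C\log(2+V)$.
\end{lemma}
\begin{proof}
The eigenvalues of $A$ have positive real parts. So $|\xi|_*^2=\int_0^\infty|e^{-sA}\xi|^2ds$
defines a Euclidean norm with
$\langle A\xi,\xi\rangle_*=\frac12|\xi|^2\geq2\kappa|\xi|_*^2$ for some $\kappa\geq c$. Consider
the horn $\{\Psi\leq0\}$, where $\Psi=|\xi|_*-e^{-\kappa z}$. On its boundary,
$E_3\Psi\leq-\kappa e^{-\kappa z}$, and the horizontal gradient $\nabla_h\Psi$ is bounded. If $ds$
denotes arc length on the horizontal sections, then
\[
(1+\nu)\,dA=\frac{|\nabla\Psi|+E_3\Psi}{|\nabla_h\Psi|}\,ds\,dz
\leq\frac{|\nabla_h\Psi|}{2|E_3\Psi|}\,ds\,dz\leq Ce^{\kappa z}ds\,dz .
\]
The sections have length at most $Ce^{-\kappa z}$, so the horn has excess at most $C$ per unit of
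height.

Take the piece of the horn between the sections of radii $C(R+r)$ and $cr$. For suitable
constants it has volume at least $R^2$, its bottom face contains a disk of radius $R$, and its top
face lies in a disk of radius $r$. Its height is at most $C\log(2+R/r)$. Using left translations,
place this piece on top of $\Omega^-$, and $\Omega^+$ on top of the piece, so that each top face
is covered by the next bottom face. The uncovered parts of the faces have $\nu=-1$ and contribute
no excess. If $\Omega^+=\emptyset$, the top face of the piece contributes at most $C$. The lemma
follows because $J$ is increasing.
\end{proof}

We next describe the lower part of a closed $H$-surface with $H$ close to one. The sliding
argument is modeled on that of the half-space theorem~\cite{HM}.

\begin{proposition}\label{prop:flat}
There exist $\eta,\de_0>0$ with the following property. If $\Sigma$ is a closed embedded
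$H$-surface with $|\sigma|\leq C_0$, $\de\leq\de_0$ and $\min_\Sigma z=0$, then $\nu\leq-1/2$ on
$\Sigma\cap\{z\leq\eta\log(1/\de)\}$.
\end{proposition}
\begin{proof}
We start with a local property.
\begin{enumerate}[(P)]
\item For each $\ve>0$ there is $\ve'>0$ such that the following holds. If $\de\leq\ve'$,
$x\in\Sigma$ and $z\geq z(x)-\ve'$ on the intrinsic ball $B_\Sigma(x,1/\ve')$, then
$|z-z(x)|\leq\ve$ and $1+\nu\leq\ve$ on $B_\Sigma(x,2)$.
\end{enumerate}
Indeed, after left translations, a sequence of counterexamples subconverges to a complete surface
with $H=1$ on which $z$ attains its minimum. By the maximum principle, this limit is a horizontal
plane with $\nu=-1$, which is a contradiction.

Fix a small $k>0$, to be specified, and take $\de_0$ small in terms of $k$. Let $g$ be the
function of Proposition~\ref{prop:bar}, extended continuously to $\{|\xi|\leq1\}$ with
$|g|\leq2k$. Over $1\leq|\xi|\leq\de^{-1/4}$, the surfaces $\{z-g(\xi)={\rm const}\}$ have upward
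mean curvature greater than $H$. Put $M=\frac k8\log(1/\de)$.

Let $x$ be the lowest point of a set $\Sigma'\subset\Sigma$ on some vertical line. {\bf We claim
that $\nu(x)\leq-1/2$} in each of the following cases:
\begin{enumerate}[(A)]
\item $\Sigma'=\Sigma$ and $z(x)<M$.
\item $\Sigma'$ is open and closed in $\Sigma\cap\{z<M\}$ and $z(x)\leq M/2$.
\end{enumerate}
We may assume that the line is the $z$-axis. A point where $z-g(\xi)$ is at most its value at $x$
has height at most $z(x)+4k$. Hence $z-g(\xi)$ attains its minimum over
$\Sigma'\cap\{|\xi|\leq\de^{-1/4}\}$ at some point $y$. Where $|\xi|=\de^{-1/4}$, this function is
at least $2M-2k$, which exceeds its value at $x$. The mean curvature comparison principle excludes
$1<|\xi(y)|<\de^{-1/4}$. Thus $|\xi(y)|\leq1$, and
\begin{equation}\label{eq:low}
z\geq z(y)-4k-k\log^+|\xi|\qquad\text{on }\Sigma'\cap\{|\xi|\leq\de^{-1/4}\}.
\end{equation}
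An intrinsic ball of fixed radius $R\geq1$ about $x$ or $y$ lies in $\Sigma'$ when $\de$ is small,
and $|\xi|\leq e^{CR}$ on it. So, given a small $\ve_1>0$, property (P) applies at $y$ with
$\ve=\ve_1$ if $k$ is small. Then $B_\Sigma(y,2)$ meets the $z$-axis, and $z(x)\leq z(y)+\ve_1$.
If $\ve_1$ and $k$ are small enough, \eqref{eq:low} now allows us to apply (P) at $x$ with
$\ve=1/2$. This fixes $k$ and proves the claim.

Let $u(p)\in[0,\infty]$ be the least height of a point of $\Sigma$ over $p$. This function is
lower semicontinuous. By case (A) and embeddedness, it is smooth near each point where $u<M$.
Hence its graph over $\{u<M\}$ is open and closed in $\Sigma\cap\{z<M\}$. Let $\Sigma'$ be the
complement of this graph in $\Sigma\cap\{z<M\}$. If $\Sigma'$ had a point with $z\leq M/2$, then
by case (B) an ascending vertical line would enter $\Omega$ at each of its first two
intersections with $\Sigma$, which is impossible. So the proposition holds with $\eta=k/16$.
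\end{proof}

We call a connected surface as in Proposition~\ref{prop:flat} \emph{normalized} if it passes
through the origin. We set
\[
T_\de=\eta\log(1/\de),
\]
and we decrease $\eta$ so that the norms $|\cdot|_t$, $0\leq t\leq T_\de$, differ by factors of at
most $\de^{-1/4}$. With $u$ as in the last proof,
$\Omega\cap\{z\leq T_\de\}=\{u(p)\leq z\leq T_\de\}$. For $0<t\leq T_\de$, let $\Delta_t$ be the
component of $\{u<t\}$ that contains $0$. We identify subsets of $\{u\leq T_\de\}$ with the graphs
over them. By \eqref{eq:n}, on a range of heights within bounded distance of $t$, the Dirichlet
integral of $u$ for the norm $|\cdot|_t$ is at most $C$ times the excess.

\begin{lemma}\label{lem:lobe}
Let $\Sigma$ be normalized, $t\leq T_\de$, and let $U$ be a component of $\{u<t\}$ with
$\min_Uu\leq t-1$. Then $\Area(U)\geq c/\de$. In particular, $\Delta_1$ has diameter at least
$c\,\de^{-1/2}$, and the part of $\Omega\cap\{z\leq2\}$ over $\Delta_1$ has volume at least
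$c/\de$.
\end{lemma}
\begin{proof}
Left translate a lowest point of $U$ to the origin. Let $\bar u=\min\{u,1\}$ on $U$ and
$\bar u=1$ elsewhere. Where $\bar u<1$, the right-hand side of \eqref{eq:graph} is at most
$C(\de+|Du|^2)$. So, for a large constant $\lambda$, the function $f=1-e^{-\lambda\bar u}\geq0$ is
a weak solution on $\R^2$ of $\div(\mathbf a\,Df)\leq C\de$, with $\mathbf a$ measurable and
uniformly elliptic. Since $f(0)=0$, the weak Harnack inequality \cite[Theorem~8.18]{GT} bounds the
mean of $f$ over $\{|p|\leq R\}$ by $C\de R^2$. For $R=c\,\de^{-1/2}$ it follows that $\bar u<1$
on at least half of this disk.
\end{proof}

\section{Topology of isoperimetric domains of large volume.}\label{sec:top}

\begin{theorem}\label{th:sphere}
Every isoperimetric domain in $X$ of sufficiently large volume is bounded by a sphere.
\end{theorem}

We will deduce Theorem~\ref{th:sphere} from the next criterion, which is used again in
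Section~\ref{sec:uniq}. Its proof contains a local version of the Liouville argument for quotients
of Jacobi functions in \cite{BCN,MPR}. To simplify the notation, we treat positive integer heights
as regular values of $z$; if they are not, move them slightly.

\begin{proposition}\label{prop:crit}
Given $C_1>0$, there exist $\ve,T_0>0$ with the following property. Let $\Sigma$ be a normalized
$H$-surface of index one, and let $T\in[T_0,T_\de]$. Suppose that $\Delta_t$ is a disk for every
regular value $t\in[2,T]$, and that
\[
\cE(z<T)\leq C_1T,\qquad \de\Area(\Sigma)\leq\ve T .
\]
Then $v>0$ on $\Sigma-\Delta_T$, and $\Sigma$ is a sphere.
\end{proposition}
\begin{proof}
The constants below do not depend on $\ve\leq1$. Let $d(t)$ be the $|\cdot|_0$-diameter of
$\Delta_t$, which is nondecreasing. By the coarea formula and \eqref{eq:n}, some curve
$\partial\Delta_t$ with $t\in(T-1,T)$ has length at most $(2C_1T\Area(\Sigma))^{1/2}$. With
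Lemma~\ref{lem:lobe}, this gives $d(T-1)\leq e^{CT}d(1)$. Put $U_j=\Delta_{j+2}-\Delta_{j-1}$. By
summing over $j$, we find $\Lambda=\Lambda(C_1)$ such that at least half of the integers
$j\in[3,T-3]$ satisfy
\begin{equation}\label{eq:good}
\cE(j-1<z<j+2)\leq\Lambda,\qquad d(j+2)\leq\Lambda\,d(j-1),\qquad\de\Area(U_j)\leq\Lambda\ve .
\end{equation}
We call these integers \emph{good}. For a good $j$ we measure distances with $|\cdot|_j$. Let
$\rho_j\geq c\,\de^{-1/4}$ be the diameter of $\Delta_j$, and let $Y_j$ be the annulus
$\overline{\Delta_{j+1}}-\Delta_j$.

\begin{assertion}\label{ass:good}
If $\ve$ is small, $T_0$ is large and $j$ is good, then:
\begin{enumerate}[(a)]
\item The two boundary curves of $Y_j$ are at distance at least $c\rho_j$.
\item The $c\rho_j$-neighborhood of $Y_j$ lies in $U_j$. On it, the estimates of
Lemma~\ref{lem:est} hold with $r=\rho_j$, and $|v|\leq C$.
\item $\max_{Y_j}v\geq1/2$.
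\end{enumerate}
\end{assertion}
\begin{proof}[Proof of the Assertion]
Let $s\in\{j-1,j,j+1\}$, $x\in\Delta_s$ and $y\notin\Delta_{s+1}$. The set $\Delta_s$ is
connected and has diameter comparable to $\rho_j$, while $\R^2-\Delta_{s+1}$ is connected and
unbounded. So each circle about $x$ with radius between $|x-y|_j$ and $c\rho_j$ meets both sets,
and $u$ runs from $s$ to $s+1$ along it. The Dirichlet integral of $u$ over $\{s<u<s+1\}$ is thus
at least $\frac1{2\pi}\log(c\rho_j/|x-y|_j)$. By \eqref{eq:good}, $|x-y|_j\geq c\rho_j$. This
proves (a) and the inclusion in (b). The third inequality in \eqref{eq:good} then gives
$\de\rho_j^2\leq C\ve$.

A point of $U_j$ with $u\leq j-2$ would belong to a component of $\{u<j-1\}$ contained in $U_j$.
For small $\ve$, this contradicts Lemma~\ref{lem:lobe} and \eqref{eq:good}. Hence $|u-j|\leq2$ on
$U_j$, and Lemma~\ref{lem:est} applies on disks of radius $c\rho_j$ centered on $Y_j$. As
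$|\xi|\leq C\rho_j$ on $U_j$, we get $|v|\leq1+C|\xi||n|\leq C$.

Let $\Gamma\subset Y_j$ be the union of the curves $\partial\Delta_t$ over the regular values
$t\in(j,j+1)$. Each has length at least $c\rho_j$, so $\int_\Gamma|n|\geq c\rho_j$. Since
$\Area(\Gamma)\leq C\rho_j^2$, we obtain $\int_\Gamma(H+\nu)\geq\frac12\int_\Gamma|n|^2\geq c$.
On the other hand, integrating \eqref{eq:flux} in $t$ gives
$\int_\Gamma(H+\nu)(v-1)\geq-2\Lambda\ve$. For small $\ve$, this implies (c).
\end{proof}

Let $m$ be a large integer. If $T_0$ is large, there are $2m$ good integers at mutual distance at
least $4$. The sets $U_j$ of the first $m$ lie in one annulus of $\Sigma$, and those of the last
$m$ lie in a disjoint annulus. As $\Sigma$ has index one, one of these annuli is stable, and so
its interior carries a positive Jacobi function $w$ (see~\cite{FS}). Let $j_1<\dots<j_m$ be the
corresponding good integers, and put $h=v/w$. Then $\div(w^2\nabla h)=0$.

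By (a), there is a cutoff function $f$ that rises from $0$ to $1$ across $Y_{j_1}$ and returns to
$0$ across $Y_{j_m}$, with $\int|\nabla f|^2\leq C$. Testing the equation with $f^2h$ and using
(b), we get
\[
\int f^2w^2|\nabla h|^2\leq4\int v^2|\nabla f|^2\leq C .
\]
Hence $\int_{U_j}w^2|\nabla h|^2\leq C/m$ for some $j\in\{j_2,\dots,j_{m-1}\}$. The set $Y_j$ is
connected and has diameter at most $C\rho_j$. By (b) and the Harnack inequality, we can multiply
$w$ by a constant so that $c\leq w\leq C$ on a $c\rho_j$-neighborhood of $Y_j$. Interior estimates
then bound the oscillation of $h$ on $Y_j$ by $C/\sqrt m$. For $m$ large, (c) implies that $v>0$
on $Y_j$.

The set $\{v<0\}$ is connected, contains the origin (where $v=-1$) and misses $Y_j$. So it lies in
$\Delta_j$, and the strong maximum principle gives $v>0$ on $\Sigma-\Delta_j$. This means that
$\xi\colon\Sigma-\Delta_j\to\R^2$ is a local diffeomorphism. It is injective on the boundary,
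which is a horizontal Jordan curve. By counting preimages, $\xi$ maps $\Sigma-\Delta_j$
diffeomorphically onto a closed disk. Therefore $\Sigma$ is a sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sphere}]
Let $\Omega$ be isoperimetric with large volume $V$, and $\Sigma=\partial\Omega$. By
Lemmas~\ref{lem:dil} and~\ref{lem:cut}, $2\de V\leq\cE(\Omega)\leq C\log V$ and
$\Area(\Sigma)\leq3V$. So we may assume that $\Sigma$ is normalized. Lemma~\ref{lem:lobe} gives
$\de V\geq c$, and hence $T_\de$ is comparable to $\log V$.

For $1\leq t\leq T_\de-3$, let $R_t$ be the $|\cdot|_t$-diameter of $\Delta_t$. Then
$c\,\de^{-1/4}\leq R_t\leq CV$. The upper bound holds because some level set with height in
$(t,t+1)$ has length at most $\Area(\Sigma)$.

\begin{assertion}\label{ass:disk}
For $1\leq t\leq T_\de-3$, the set $\{u<t+2\}$ contains a $|\cdot|_t$-disk of radius
$r=R_t/\log^3V$.
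\end{assertion}
\begin{proof}[Proof of the Assertion]
As $\Delta_t$ is connected, there are at least $c\log^3V$ disjoint disks of radius $3r$ centered
at points of $\Delta_t$. If the assertion fails, each center is within distance $r$ of a point $y$
with $u(y)\geq t+2$. Let $f=\min\{(u-t)^+,1\}$. Since $\nu\leq-1/2$, we have $f=1$ on a disk of
radius $c$ about $y$. Also, $f$ vanishes somewhere on each circle about $y$ with radius in
$[r,2r]$, because these circles meet $\Delta_t$.

If $f$ has mean at least $1/2$ on all these circles, its angular derivative contributes at least
$c$ to its Dirichlet integral. Otherwise its radial derivative contributes at least $c/\log r$.
In both cases the Dirichlet integral of $f$ over the disk of radius $3r$ is at least $c/\log V$.
Adding over the disks gives $\cE(\Omega)\geq c\log^2V$, a contradiction.
\end{proof}

Apply Lemma~\ref{lem:cut} with $\Omega^-=\emptyset$, $R^2=2V$ and
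$\Omega^+=\Omega\cap\{z\geq3\}$. By Assertion~\ref{ass:disk} with $t=1$, we can take
$r=c\,\de^{-1/2}/\log^3V$. Using also \eqref{eq:dV}, we obtain for all large $V$
\begin{equation}\label{eq:loglog}
J(2V)-J(V)\leq C\log\log V,\qquad\de V\leq C\log\log V .
\end{equation}

{\bf We claim that $\Delta_s$ is a disk for every regular value $s\in[2,T_\de/3]$.} Otherwise,
$\R^2-\overline{\Delta_s}$ has a bounded component $P$. Put $t=2T_\de/3$. For
$s\leq\lambda\leq t$, let $b(\lambda)$ be the Lebesgue measure of
$P_\lambda=P\cap\{u>\lambda\}$. Since $\de>0$, equation \eqref{eq:graph} shows that $u$ has no
local maximum below height $T_\de$. So $P$ contains a point with $u\geq t+1$, and therefore
$b(t)\geq c$. Also $b(s)\leq V^C$.

For regular $\lambda$ we have $-b'(\lambda)=e^{2\lambda}\int_{\partial P_\lambda}|\nu|/|n|$. The
isoperimetric inequality in the plane $\{z=\lambda\}$ and the Cauchy--Schwarz inequality give
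\[
4\pi e^{-2\lambda}b\leq{\rm Length}(\partial P_\lambda)^2
\leq-2e^{-2\lambda}b'\int_{\partial P_\lambda}|n| .
\]
Hence the part of $\Sigma\cap\{z<t\}$ over $P$ has excess at least
\[
\frac12\int_s^t\!\!\int_{\partial P_\lambda}|n|\,d\lambda
\geq\pi\int_s^t\frac{d\lambda}{-(\log b)'}\geq\frac{\pi(t-s)^2}{\log(b(s)/b(t))}\geq c\log V .
\]

We now fill the hole. Let $\hat u=s$ on $P$ and $\hat u=u$ elsewhere, and set
\[
\Omega^-=\{(p,z)\mid p\in\Delta_t\cup P,\ \hat u(p)\leq z\leq t\},\qquad
\Omega^+=\Omega\cap\{z\geq t+2\}.
\]
The new face $P\times\{s\}$ has no excess. The top face of $\Omega^-$ has diameter $R_t$, and
$\Vol(\Omega^-)\geq c/\de\geq cV/\log V$ by Lemma~\ref{lem:lobe}. Lemma~\ref{lem:cut} and
Assertion~\ref{ass:disk} yield
\[
J(cV/\log V)\leq J(V)-c\log V+C\log\log V .
\]
But iterating \eqref{eq:loglog} gives $J(V)-J(cV/\log V)\leq C(\log\log V)^2$. This contradiction
proves the claim.

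By the claim, \eqref{eq:loglog} and the bound $\cE(\Omega)\leq C\log V$,
Proposition~\ref{prop:crit} applies with $T=T_\de/3$. So $\Sigma$ is a sphere.
\end{proof}

\section{Uniqueness of isoperimetric domains.}\label{sec:uniq}

By Theorem~\ref{th:sphere} and (S), it remains to exclude two isoperimetric spheres with the same
large volume and different mean curvatures. We first sharpen \eqref{eq:loglog}.

\begin{lemma}\label{lem:bdd}
For large $V$ we have $J(2V)-J(V)\leq C$, and every isoperimetric domain of volume $V$ satisfies
$c\leq\de V\leq C$.
\end{lemma}
\begin{proof}
We already know that $\de V\geq c$. The boundary of the domain is a normalized sphere, and
$\ell=\de^{-1/2}$ at the origin. By Lemma~\ref{lem:ell},
\begin{equation}\label{eq:bottom}
\Delta_1\text{ contains a disk of radius }c\,\de^{-1/2}.
\end{equation}
Put $x(V)=J(2V)-J(V)$. Apply Lemma~\ref{lem:cut} with $\Omega^-=\emptyset$, $R^2=2V$ and
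$\Omega^+=\Omega\cap\{z\geq1\}$. Together with \eqref{eq:dV}, it gives
\[
x(V)\leq C\log(2+\de V)\leq C\log(2+x(V/2)).
\]
By induction over dyadic intervals, $x$ is bounded. So is $\de V$, by \eqref{eq:dV}.
\end{proof}

The spheres whose mean curvatures lie between those of two isoperimetric spheres need not be
isoperimetric. For this reason, the next result is stated for almost minimizing spheres. Let
$V(H)$ be the algebraic volume enclosed by $S_H$.

\begin{proposition}\label{prop:der}
Let $K\geq1$, and consider the embedded normalized spheres $S_H=\partial\Omega$ whose volume
$V=V(H)$ satisfies
\begin{equation}\label{eq:almost}
\de V\leq K,\qquad\cE(\Omega)\leq J(V)+K .
\end{equation}
\begin{enumerate}[1.]
\item There is $t_0=t_0(K)$ such that $v>0$ on $S_H\cap\{z\geq t_0\}$ when $V$ is large.
\item $\de\,V'(H)/V(H)\to-1$ as $V\to\infty$, uniformly over these spheres and over $A\in\cA$.
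\end{enumerate}
\end{proposition}
\begin{proof}
Write $\Sigma=S_H$. Since $z$ has only two critical points, the regular horizontal sections of
$\Omega$ are disks, and $\Sigma\cap\{z<t\}=\Delta_t$ for $t\leq T_\de$. As before,
\eqref{eq:bottom} holds, $\Area(\Sigma)\leq3V$ and $\de V\geq c$.

For $1\leq t\leq T_\de$, apply Lemma~\ref{lem:cut} with $\Omega^-=\emptyset$, $R^2=V$,
$\Omega^+=\Omega\cap\{z\geq t\}$ and $r=c\,e^{-Ct}\de^{-1/2}$. By \eqref{eq:almost}, we get
$\cE(z<t)\leq Ct$. As $\de\Area(\Sigma)\leq3K$, Proposition~\ref{prop:crit} applies with $T$ equal
to a large integer $t_0(K)$. This proves item~1.

For item~2 we need uniform control of the whole sphere. For integers $j\geq0$, let
$Z_j=\Sigma\cap\{j\leq z\leq j+1\}$, which is connected, and let $\cE_j$ be its excess. Let $a(t)$
be the area of $\Omega\cap\{z=t\}$. Since $F$ is divergence free,
\begin{equation}\label{eq:a}
a(t)=\int_{\Sigma\cap\{z>t\}}v ,
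\end{equation}
so $a$ is nonincreasing for $t\geq t_0$. The divergence theorem for $E_3$ and for the divergence
free field $e^{2z}E_3$ gives
\begin{gather}
\Area(Z_j)=\cE_j+2\int_j^{j+1}a(t)\,dt+a(j+1)-a(j),\label{eq:Z}\\
a(t')\geq e^{-2(t'-t)}a(t)-\cE(t<z<t')\qquad\text{for }t<t'.\label{eq:aa}
\end{gather}
In particular, $\Area(Z_j)\leq\cE_j+2a(j)$ for $j\geq t_0$.

\begin{assertion}\label{ass:slab}
$\cE_j\leq C$ for all $j$.
\end{assertion}
\begin{proof}[Proof of the Assertion]
Let $\cE_*=\cE_j$ be the largest of these numbers. We may assume that $j\geq t_0+2$. Put
$a_*=a(j-1)$. By the coarea formula, there are regular values $t_1\in(j-1,j)$ and
$t_2\in(j+1,j+2)$ whose level curves have length at most
$R=(2\cE_*(\cE_*+2a_*))^{1/2}$. Let $\Omega^-=\Omega\cap\{z\leq t_1\}$, which has volume at least
$c/\de\geq cV$.

Suppose that $a_*\geq6e^6\cE_*$. Then $a(t_2)\geq ca_*$ by \eqref{eq:aa}. The area of a planar
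Jordan domain is at most its inradius times its perimeter, so the section at height $t_2$ contains
a disk of radius $r=ca_*/R$. In this case we take $\Omega^+=\Omega\cap\{z\geq t_2\}$. If instead
$a_*<6e^6\cE_*$, we take $\Omega^+=\emptyset$ and $r=1$. In both cases $R/r\leq C\cE_*$, and
Lemma~\ref{lem:cut} gives
\[
J(cV)\leq\cE(\Omega)-\cE_*+C\log(2+\cE_*).
\]
By \eqref{eq:almost} and Lemma~\ref{lem:bdd}, $\cE_*\leq C+C\log(2+\cE_*)$, which bounds $\cE_*$.
\end{proof}

Consider the measure $d\mu=\ell^{-2}dA=(H+\nu)\,dA$. Then
$\mu(Z_j)=\cE_j+\de\Area(Z_j)\leq C$. Fix a small constant $c_0$. By Lemma~\ref{lem:ell}, on each
ball $B_\Sigma(x,c_0\ell(x))$ the function $\ell$ is comparable to $\ell(x)$, and $z$ differs from
$z(x)$ by at most $1/2$. After rescaling by $1/\ell(x)$, these balls are uniformly bi-Lipschitz to
a Euclidean disk, and the potential $q$ is uniformly bounded. (They are almost horizontal graphs
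when $\ell(x)$ is large; otherwise use the bound on $\sigma$.) So the Harnack and Poincar\'e
inequalities hold uniformly on them. These balls, and the concentric ones of any fixed fraction of
the radius, have $\mu$-measure at least $c$. It follows that:
\begin{enumerate}[(Q)]
\item Each $Z_j$ is covered by a connected chain of at most $C$ balls $B_\Sigma(x,c_0\ell(x)/10)$
with $x\in Z_j$. In particular, $\max_{Z_j}\ell\leq C\min_{Z_j}\ell$, and $Z_j$ has diameter at
most $C\min_{Z_j}\ell$ in $\Sigma$.
\end{enumerate}

\begin{assertion}\label{ass:v}
There is an integer $t_*=t_*(K)$ such that $c\leq v\leq C$ on $\Sigma\cap\{z\geq t_*\}$. For
$j\geq t_*+1$ we have $\de\,a(j)\leq Ce^{-cj}$, and $\de\ell^2\leq Ce^{-cj}$ on $Z_j$.
\end{assertion}
\begin{proof}[Proof of the Assertion]
For $j\geq t_0+1$, item~1, (Q) and the Harnack inequality give $\max_{Z_j}v\leq C\min_{Z_j}v$. If
$Z_j$ contains the highest point of $\Sigma$, then $v=1$ at that point. Any other nonempty $Z_j$
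contains a ball as above, so $\mu(Z_j)\geq c$. Integrating \eqref{eq:flux}, we see that the
$\mu$-mean of $v$ on $Z_j$ differs from $1$ by at most $C\de\Area(Z_j)\leq C\de(1+a(j))$. Since $a$
is nonincreasing, $\de\,a(j)\leq\de V/(j-t_0)$. So this mean lies in $[1/2,1]$ for $j\geq t_*$,
which gives the bounds on $v$.

For $j\geq t_*$, equations \eqref{eq:a} and \eqref{eq:Z} now give
\[
a(j)-a(j+1)\geq c\Area(Z_j)\geq c\,(3a(j+1)-a(j)).
\]
Hence $a(j)$ and $\Area(Z_j)$ are at most $Ce^{-cj}/\de$. The bound on $\ell$ follows because the
ball $B_\Sigma(x,c_0\ell(x))$ has area at least $c\,\ell(x)^2$.
\end{proof}

The outward normal speed $w$ of the family $H\mapsto S_H$ satisfies $Lw=-2$ and
$\int_\Sigma w=V'(H)$. The Jacobi functions induced by right invariant fields have mean zero, and
they realize every 1-jet at the origin. Indeed, $v=-1$ there, while the two components of
$e^{-zA^T}n$ vanish there with independent differentials, by (S). Adding such a function to
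$-2\de w$, we obtain a function $\Phi$ with
\[
L\Phi=4\de,\qquad\int_\Sigma\Phi=-2\de\,V'(H),\qquad\Phi(0)=0,\quad\nabla\Phi(0)=0 .
\]
Put $m=1+\sup_{\{z\leq t_*+2\}}|\Phi|$. {\bf We claim that for $j\geq t_*+1$,}
\begin{equation}\label{eq:tail}
\int_{Z_j}\Phi^2d\mu\leq Cjm^2,\qquad\de\int_{Z_j}|\Phi|\,dA\leq Cm\sqrt j\,e^{-cj}.
\end{equation}
Let $f=\min\{(z-t_*)^+,1\}$ and $h=f\Phi/v$, extended by zero to $\{z\leq t_*\}$. Applying the
Poincar\'e inequality along the chains in (Q), and then the Cauchy--Schwarz inequality, we get
$\int_{Z_j}h^2d\mu\leq Cj\,\|\nabla h\|_{L^2}^2$. As $dA=\ell^2d\mu$ and $\de\ell^2\leq1$,
Assertion~\ref{ass:v} gives
\[
\de\int_{Z_j}|h|\,dA\leq C\sqrt j\,e^{-cj}\|\nabla h\|_{L^2}\qquad(j\geq t_*).
\]
Testing the equation $\div(v^2\nabla(\Phi/v))=4\de v$ with $fh$, we find
\[
\int v^2|\nabla h|^2=\int\Phi^2|\nabla f|^2-4\de\int fvh\leq Cm^2+C\|\nabla h\|_{L^2}.
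\]
Thus $\|\nabla h\|_{L^2}\leq Cm$, and \eqref{eq:tail} follows.

Now take any sequence of spheres satisfying \eqref{eq:almost} with $V\to\infty$. It suffices to
prove item~2 along a subsequence, so we assume that $A$ converges and that
$m\to m_\infty\in[1,\infty]$. Consider the rescaled functions $u(\de^{-1/2}p)$. By (Q), on each
set $\{z\leq t\}$ we have $c(t)\leq\de\ell^2\leq1$. So the rescaled sublevel sets are connected
and uniformly bounded, and Lemma~\ref{lem:est} bounds all derivatives on them. A subsequence
converges smoothly on compact sets to a proper function $\hat u\colon U\to[0,\infty)$, defined on
a connected open set $U\subset\R^2$. By \eqref{eq:graph},
\begin{equation}\label{eq:limit}
\mathcal M[\hat u]:=e^{2\hat u}\Big(\div\big(B(\hat u)D\hat u\big)
-\tfrac12\langle B'(\hat u)D\hat u,D\hat u\rangle\Big)=2 .
\end{equation}
(For $\H^3$, this is Liouville's equation.) The induced metrics, multiplied by $\de$, converge to
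$|e^{-\hat uA}dp|^2$, which is the metric that we use on $U$. The operator $\mathcal M$ is the
limit of the operators $2(H-1)/\de$ acting on rescaled graphs. Hence $\de^{-1}L$ converges to the
linearization $\hat L$ of $\mathcal M$ at $\hat u$. The index form $\hat Q$ of $\hat L$ has index
at most one on compactly supported functions.

Equation \eqref{eq:limit} has a scaling property that \eqref{eq:graph} lacks:
$\mathcal M[\hat u(s\,\cdot)]=2s^2$. Differentiating at $s=1$, we see that
\[
\varphi=\langle p,D\hat u\rangle\qquad\text{satisfies}\qquad\hat L\varphi=4 .
\]
The function $\varphi$ vanishes at $0$ together with its gradient. It is bounded, because it is
the limit of $\langle\xi,n\rangle$ and, at any fixed height, the level curve surrounds the
$z$-axis, so that $|\xi|\leq C\ell$ by (Q).

By \eqref{eq:tail} and elliptic estimates, $\Phi/m$ subconverges smoothly on compact sets to a
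function $\hat\Phi$. Then $\psi=\hat\Phi-\varphi/m_\infty$ satisfies
\[
\hat L\psi=0,\qquad\psi(0)=0,\quad\nabla\psi(0)=0,\qquad
\int_{\{j<\hat u<j+1\}}\psi^2|\nabla\hat u|^2\leq Cj\quad\text{for large }j .
\]
As $\sum1/j=\infty$, there are compactly supported functions $f_k$ of $\hat u$, equal to one on
sets that exhaust $U$, with $\int\psi^2|\nabla f_k|^2\to0$.

{\bf We claim that $\psi=0$.} We adapt Cheng's nodal argument~\cite{Ch}. If $\psi\neq0$, then at
least four nodal sectors of alternating signs meet at $0$. Since $U$ is planar, the Jordan curve
theorem provides two distinct nodal domains $U_1,U_2$ of the same sign, say positive. Let $\psi_i$
equal $\psi$ on $U_i$ and zero elsewhere. Then
$\hat Q(f_k\psi_i)=\int\psi_i^2|\nabla f_k|^2\to0$. Choose a bump function $\chi_i\geq0$ with
small support around a point of $\partial U_i\cap U$ where $\nabla\psi\neq0$. For large $k$,
\[
\hat Q(f_k\psi_i,\chi_i)=-\int_{\partial U_i}\chi_i|\nabla\psi|<0 .
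\]
So $\hat Q(f_k\psi_i+s\chi_i)<0$ for small $s>0$ and large $k$. The supports of these two
functions meet in a set of measure zero, which contradicts the index bound. The claim is proved.

If $m_\infty=\infty$, the claim gives $\hat\Phi=0$, contrary to the definition of $m$. So
$m_\infty<\infty$ and $\Phi\to\varphi$. Integration by parts gives
\[
\int_{\{\hat u<t\}}\varphi\,e^{-2\hat u}dp=\int_{\{\hat u<t\}}(e^{-2\hat u}-e^{-2t})\,dp
=2\lim\de\Vol(\Omega\cap\{z<t\}).
\]
By \eqref{eq:tail} and Assertion~\ref{ass:v}, the contributions of $\{z>t\}$ to
$\de\int_\Sigma\Phi$ and to $\de V$ tend to zero uniformly as $t\to\infty$. Hence
$\de\int_\Sigma\Phi-2\de V\to0$. Since $\int_\Sigma\Phi=-2\de V'(H)$ and $\de V\geq c$, item~2
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:large}]
By Theorem~\ref{th:sphere} and (S), each isoperimetric domain of large volume $V_*$ is a ball
bounded by a sphere $S_H$. Suppose that two values $H_1<H_2$ occur for the same $V_*$. By
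Lemma~\ref{lem:bdd}, the numbers $\de_i=H_i-1$ satisfy $\de_2/\de_1\leq C$ and
$\de_2V_*\leq C$. Consider the property
\begin{enumerate}[(R)]
\item $S_H$ is embedded and $-2<\de\,V'(H)/V(H)<-1/2$.
\end{enumerate}
This is an open condition on $H$, and it holds at $H_2$ by Proposition~\ref{prop:der}. Suppose
that it holds on $(H',H_2]$ for some $H'\in[H_1,H_2)$. On $[H',H_2]$ we then have
$V_*\leq V(H)\leq(\de_2/\de_1)^2V_*$. Since $d\cE=2\de\,dV$ along the family and $J$ is
increasing, \eqref{eq:almost} holds on this interval with a constant $K$ independent of $V_*$.

We check that $S_{H'}$ is embedded. Normalize the spheres so that their lowest point is the
origin. By Proposition~\ref{prop:flat} and item~1 of Proposition~\ref{prop:der}, the limit
$S_{H'}$ has $\nu\leq-1/2$ on $\{z\leq t_0\}$ and $v\geq0$ on the connected set $\{z>t_0\}$. As
$v=1$ at the highest point, $v>0$ on the latter set. A self-intersection of a limit of embedded
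surfaces is tangential, and the two normals there are opposite because $G$ is injective. Then both
$\nu$ and $v$ take opposite values on the two sheets, which is impossible at any height.

So Proposition~\ref{prop:der} applies to $S_{H'}$, and (R) holds at $H'$. We conclude that (R)
holds on $[H_1,H_2]$. Hence $V(H_1)>V(H_2)$, a contradiction. Together with (S), this proves
item~1.

By item~1 and (I2), the strictly concave function $J$ is differentiable for large $V$. The mean
curvature $1+J'(V)/2$ of the isoperimetric sphere is therefore continuous and strictly decreasing.
It tends to $1$ by Lemma~\ref{lem:bdd}, which gives item~2. Item~3 follows from the same lemma and
integration of $J'=2\de$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
Let $V_0$ be given by Theorem~\ref{th:large} for
$\cA=\{A(\alpha,\beta)\mid\alpha\leq1/2,\ \beta\leq\beta_0\}$. Consider sequences
$\alpha_k\to0$, $\beta_k\leq\beta_0$ and $V_k\leq V_0$. Let $\Sigma_k,\Sigma_k'$ be isoperimetric
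surfaces of volume $V_k$ in the corresponding spaces, with mean curvatures $H_k,H_k'$. We show
that, along a subsequence, they are eventually spheres with $H_k=H_k'$.

Rescale so that the volumes equal one. After passing to a subsequence, the ambient spaces converge
smoothly to a simply connected space of constant nonpositive curvature. The areas are bounded by
comparison with geodesic balls. The mean curvatures are bounded because $2HV\leq\Area$, by
Lemma~\ref{lem:dil}. The second fundamental forms are bounded by the blow-up argument for (I3). As
the surfaces are connected, after left translations they subconverge smoothly to closed immersed
surfaces of constant mean curvature that are stable for volume-preserving variations. By
\cite{BCE}, the limits are round spheres. They enclose volume one, so we may assume that they are
the same sphere $S$. In particular, $\Sigma_k$ and $\Sigma_k'$ are spheres for large $k$.

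Suppose that $H_k\neq H_k'$, and write $\Sigma_k'$ as the normal graph of a function $f_k\to0$
over $\Sigma_k$. A nonzero right invariant field has no zeros, so it cannot be everywhere tangent
to $S$. Hence the normal components of these fields span the three-dimensional kernel of the
Jacobi operator $L$ of $S$. By the implicit function theorem, after a small left translation of
$\Sigma_k'$ we may assume that $f_k$ is $L^2$-orthogonal to the corresponding functions on
$\Sigma_k$.

Divide $(f_k,H_k'-H_k)$ by $\|f_k\|_\infty+|H_k'-H_k|$. By Schauder estimates, we obtain a nonzero
limit $(f,h)$ with $Lf=-2h$, $\int_Sf=0$ and $f\perp\ker L$. The potential of $L$ is constant, so
integration gives $h=0$. Then $f=0$, a contradiction.

Thus, for small $\alpha$, the isoperimetric domain of each volume is a ball, and it is unique up
to left translation by (S). As in the previous proof, $1+J'/2$ is continuous and strictly
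decreasing, now on all of $(0,\infty)$. It tends to $1$ as $V\to\infty$, and to $\infty$ as
$V\to0$ because $I(V)\sim(36\pi V^2)^{1/3}$. So every $S_H$ with $H>1$ is embedded and bounds an
isoperimetric domain.
\end{proof}

\section{Appendix.}

\begin{proposition}\label{prop:bar}
For every sufficiently small $k>0$ there is a smooth function $g$ on $\{|\xi|\geq1\}$ such that:
\begin{enumerate}[1.]
\item $\big|g(\xi)+k\log|\xi|\big|\leq2k$.
\item The surfaces $\{z-g(\xi)={\rm const}\}$ have mean curvature $H_g\geq1+k/(4|\xi|^3)$ with
respect to the normal along which $z-g(\xi)$ increases.
\end{enumerate}
\end{proposition}
\begin{proof}
Here $\nabla$ and $\div$ refer to the Euclidean $\xi$-plane, with polar coordinates $(r,\theta)$
and polar frame $e_r,e_\theta$. Put $\omega=1+\langle A\xi,\nabla g\rangle$. The unit normal along
which $z-g(\xi)$ decreases is $(n,\nu)=(\nabla g,-\omega)/(\omega^2+|\nabla g|^2)^{1/2}$. On
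functions of $\xi$, the fields $E_1,E_2$ act as partial derivatives and $E_3$ acts as
$-\langle A\xi,\nabla\rangle$. Taking the ambient divergence of the normal, we get
\[
2(H_g-1)=\div\big(n-(1+\nu)A\xi\big).
\]
If $|\nabla g|\leq Ck/r$ and $|\nabla^2g|\leq Ck/r^2$, then $\omega=1+O(k)$ and
\begin{equation}\label{eq:Y}
2(H_g-1)=\div Y[g]+O(k^3r^{-4}),\qquad
Y[g]=\frac{\nabla g}{\omega}-\frac{|\nabla g|^2}{2\omega^2}A\xi .
\end{equation}

We first solve $\div Y[g_0]=0$ with $g_0=k(h(\theta)-\log r)$. The field $Y[g_0]$ is homogeneous of
degree $-1$, so it is divergence free if
\[
\frac rk\langle Y[g_0],e_\theta\rangle
=\frac{h'}{\omega}-\frac{k(1+h'^2)\langle Ae_r,e_\theta\rangle}{2\omega^2},
\qquad\omega=1+k\langle Ae_r,h'e_\theta-e_r\rangle,
\]
equals a constant $\lambda$. For small $k$ and $\lambda$, the implicit function theorem solves this
relation as $h'=P(\theta,\lambda,k)$, where $P$ is smooth, periodic in $\theta$, and
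$P(\theta,\lambda,0)=\lambda$. A second application gives $\lambda=\lambda(k)=O(k)$ with
$\int_0^{2\pi}P\,d\theta=0$. We obtain a periodic solution $h$ with $\|h\|_{C^2}=O(k)$.

Now let $g=g_0+k/r$, which satisfies item~1. The derivative of $Y$ with respect to $\nabla g$ is
the identity plus $O(k)$. So $Y[g]-Y[g_0]=({\rm Id}+\mathbf m)\nabla(k/r)$ for a matrix function
with $|\mathbf m|+r|\nabla\mathbf m|\leq Ck$. The Euclidean Laplacian of $1/r$ is $r^{-3}$, and
thus \eqref{eq:Y} gives $2(H_g-1)=kr^{-3}(1+O(k))$. This proves item~2.
\end{proof}

\end{document}
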